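\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defin}[theo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\om}{\underline{\omega}}
\newcommand{\dR}{\mathrm{dR}}
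\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\square$\medskip}

\title{\Large Integral cohomology of Hilbert modular varieties\\ beyond the Fontaine--Laffaille range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The starting point of this article is the theorem that closes Section 7 of Dimitrov and Tilouine \cite{DT}. It describes the integral $p$-adic cohomology of the Hilbert modular variety $M$ of a totally real field of degree $d$, with coefficients in the local system $\V_n$, at a prime of good reduction such that
$$\textstyle\sum_\tau (n_\tau+1)\le p-2 .$$
This is the Fontaine--Laffaille bound. Even for constant coefficients it excludes all primes $p\le d+1$.

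We show that the comparison of torsion \'etale and coherent cohomology holds with the sum replaced by the maximum. If $n_\tau+1\le p-2$ for each $\tau$, then for all $i$ and $m$, and whatever the degree $d$,
$$\rH^i(M^{\rm an},\V_n/p^m)\;\cong\;\rH^i_{\dR}(\Mb,\cV_n/p^m)\;\cong\;\bigoplus_{J}\rH^{i-|J|}(\Mb,\om^{\kappa(J)}/p^m).$$
Here the $\om^{\kappa(J)}$ are the terms of the Bernstein--Gelfand--Gelfand (BGG) complex. Modulo $p$, the three Hecke modules have the same semisimplification (Theorem \ref{hilbert}).

We deduce this from a general result in integral $p$-adic Hodge theory (Theorem \ref{main}). Consider a smooth proper scheme over a ring of Witt vectors whose logarithmic cotangent bundle is a direct sum of integrable subbundles of rank at most $p-2$. Then its \'etale, de Rham and Hodge cohomology groups are isomorphic in every degree, torsion included. There is no bound on the dimension.

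Such isomorphisms are known in degrees less than $p-1$, by work of Fontaine--Messing \cite{FM}, Faltings \cite{Fa}, Caruso \cite{Ca}, Min \cite{Min}, Li--Liu \cite{LL} and Koshikawa--Yao \cite{KY}. Bounds of the Fontaine--Laffaille type are likewise assumed for Shimura varieties in \cite{MT}, \cite{Di} and \cite{LS}. In arbitrary degree, Bhatt, Morrow and Scholze \cite{BMS} prove an inequality between \'etale and crystalline torsion, and it can be strict. Petrov \cite{Pe} has shown that the Hodge to de Rham spectral sequence of a liftable variety of dimension $p+1$ need not degenerate. For a split cotangent bundle, degeneration \emph{modulo $p$} follows from the product argument of Deligne--Illusie \cite{DI}; see Zhang \cite{Zh} for a version with coefficients. What is new here, as far as we know, is the comparison with \'etale cohomology, together with degeneration modulo higher powers of $p$.

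The isomorphisms we obtain are not canonical. We do not treat ramified primes, nor the weights $n_\tau=p-2$ and $n_\tau=p-1$. The sections are as follows.

\tableofcontents

\section{Varieties with split cotangent bundle.}

References: \cite{BS}, \cite{Ko}, \cite{KY}.

\subsubsection*{Notation.}
Let $p$ be an odd prime, $k$ a perfect field of characteristic $p$, $W=W(k)$ and $K=W[1/p]$. Put
$$\fS=W[[u]],\qquad E=u-p,\qquad c=p-2 .$$
Let $\varphi$ be the Frobenius lift on $\fS$ with $\varphi(u)=u^p$. We allow $m=\infty$, with the convention $p^\infty=0$. Base changes and quotients of complexes are derived.

Let $X$ be a smooth proper $W$-scheme, $D\subset X$ a relative divisor with simple normal crossings, and $U=X\setminus D$. We write $\Omega=\Omega^1_{X/W}(\log D)$ and $\Omega^j=\wedge^j\Omega$. De Rham and Hodge cohomology are always logarithmic. Our hypothesis is:

\medskip
\noindent{\bf (S)} $\Omega=\bigoplus_{\tau}\Omega_\tau$, where each $\Omega_\tau$ has rank at most $c$ and ${\rm d}\Omega_\tau\subset\Omega_\tau\wedge\Omega$.
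\medskip

The last condition says that the annihilator $T^\tau$ of $\Omega_\tau$ in $T=\Omega^\vee$ is closed under the Lie bracket. We do not assume that $T^\tau/p$ is closed under $p$-th powers.

\subsubsection*{Breuil--Kisin cohomology.}
Let $\fM$ be the logarithmic prismatic cohomology of $(X,D)$ over the prism $(\fS,(E))$, with trivial log structure on $\fS$. We use the following facts (\cite{KY}, Theorems 2 and 7).

\begin{itemize}
\item $\fM$ is a perfect complex, and $\fM/E$ has a finite filtration with graded pieces $R\Gamma(X,\Omega^j)[-j]$.
\item The Frobenius $\varphi^*\fM\to\fM$ is an isomorphism after inverting $E$, and $\varphi^*\fM/E\simeq R\Gamma_{\dR}(X)$.
\item Let $\mathbf C^\flat$ be the tilt of a completed algebraic closure of $K$. Along the usual flat map $\fS\to W(\mathbf C^\flat)$ there is a natural isomorphism
\begin{equation}\label{etale}
\rH^i(\varphi^*\fM/p^m)\otimes_{\fS}W(\mathbf C^\flat)\cong \rH^i_{\et}(U_{\overline K},\Z_p/p^m)\otimes_{\Z_p} W(\mathbf C^\flat).
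\end{equation}
\end{itemize}

For finite $m$, the isomorphism (\ref{etale}) is the \'etale comparison of {\it loc.\ cit.}, combined with the triviality of \'etale $\varphi$-modules over $W(\mathbf C^\flat)$. We have also used that the Kummer \'etale cohomology of $(X,D)_{\overline K}$ is the \'etale cohomology of $U_{\overline K}$.

\subsubsection*{Statement of the theorem.}

\begin{theo}\label{main}
Assume {\bf (S)} and put $C_j=R\Gamma(X,\Omega^j)[-j]$.

\noindent{\rm (i)} Both $\fM$ and $\varphi^*\fM$ are isomorphic to $\bigoplus_j C_j\otimes_W\fS$. The isomorphisms can be chosen so that the Frobenius is multiplication by $E^j$ on the $j$-th summand.

\noindent{\rm (ii)} With its Hodge filtration, $R\Gamma_{\dR}(X)$ is isomorphic to the split filtered complex $\bigoplus_j C_j$.

\noindent{\rm (iii)} For all $i$ and all $1\le m\le\infty$ there are isomorphisms of $W$-modules
$$\rH^i_{\et}(U_{\overline K},\Z_p/p^m)\otimes_{\Z_p} W\;\cong\;\rH^i(X,\Omega^\bullet/p^m)\;\cong\;\bigoplus_j\rH^{i-j}(X,\Omega^j/p^m).$$
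\end{theo}

\begin{rem}
The idea of the proof is as follows. The complex $\varphi^*\fM$ is a deformation of de Rham cohomology which is constant modulo $E^p$. Under {\bf (S)}, the Hodge filtration can be represented by products of ideals, one for each $\tau$, each of weight at most $c$. We lift these ideals separately. An error of size $E^p$ then affects a single factor, so it costs at most $c$ steps of the filtration. The Nygaard filtration would allow $p$ steps. This gain, together with the Frobenius, forces the deformation to be constant.

The expectation that a Hilbert modular variety behaves like a product of curves is the plectic philosophy of Nekov\'a\v r and Scholl \cite{NS}.
\end{rem}

\section{A rigidity statement for graded complexes.}

For $j\in\Z$ put $\rho(j)=\max(0,\lceil j/c\rceil)$. Consider the graded ring
$$R=\bigoplus_{j\in\Z}E^{p\rho(j)}\fS\,t^{-j}=\fS[t,w]/(wt^c-E^p),\qquad w=E^pt^{-c},$$
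in which $t^{-j}$ has degree $j$. It is noetherian. Its unique maximal homogeneous ideal is $\fm=(p,u,t,w)$, with residue field $k$. Define $\fS$-algebra maps $\alpha,\beta:R\to\fS$ by
$$\alpha(xt^{-j})=x,\qquad \beta(xt^{-j})=xE^{-j}.$$
Then $\beta(t)=E$ and $\beta(w)=E^2$, so $\beta(\fm)\subset(p,u)$.

For $x\in\fS$ let $v(x)$ be the $u$-adic valuation of $x$ modulo $p$. Every homogeneous $r\in R$ satisfies
\begin{equation}\label{ineq}
v(\alpha(r))\le \tfrac p2\,v(\beta(r)).
\end{equation}
This is clear in degrees $j\le0$. If $r=xt^{-j}$ with $j>0$, then $v(x)\ge pj/c$, so $v(x)-j\ge(1-c/p)v(x)=2v(x)/p$. Both sides of (\ref{ineq}) are finite if $r\notin pR$.

A complex of free modules over a local (or graded local) ring is called \emph{minimal} if its differential vanishes over the residue field.

\begin{prop}\label{rigid}
Let $(C,\partial)$ be a bounded minimal complex of graded free $R$-modules of finite rank. Suppose that $\varphi^*\beta^*C$ and $\alpha^*C$ are quasi-isomorphic. Then
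$$C\cong\bigoplus_j C'_j\otimes_W R\,\varepsilon_j ,$$
where $\varepsilon_j$ has degree $j$ and the $C'_j$ are complexes of free $W$-modules.
\end{prop}

\pf We argue by induction on the total rank, and may assume $\partial\ne0$.

The complex $\varphi^*\beta^*C$ is minimal. The complex $\alpha^*C$ has the same ranks and the same cohomology over $k$, so it is minimal too. Hence the two are isomorphic as complexes. In particular, the entries of their differentials generate the same ideal of $\fS$.

Write $\partial=p^a\partial'$ with $\partial'\not\equiv0\bmod p$. Define the valuation of a matrix as the least valuation of an entry. By the previous paragraph and (\ref{ineq}),
$$p\,v(\beta(\partial'))=v(\alpha(\partial'))\le\tfrac p2\,v(\beta(\partial'))<\infty .$$
Thus $v(\beta(\partial'))=0$. Some entry of $\partial'$ therefore lies outside $\fm$, and it is a unit of degree $0$.

Since $\partial'^2=0$, Gaussian elimination splits off from $(C,\partial)$ a summand of the form $R\varepsilon_j\xrightarrow{p^a}R\varepsilon_j$. The functors $\varphi^*\beta^*$ and $\alpha^*$ take isomorphic values on this summand. By the Krull--Schmidt theorem over the complete local ring $\fS$, they also take isomorphic values on the complement. The induction hypothesis applies to the complement. \epf

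The use of the Frobenius to multiply $u$-adic valuations by $p$ is familiar from the low degree results \cite{Ca}, \cite{Min}, \cite{LL}. In Proposition \ref{rigid} the degrees $j$ are arbitrary, and the inequality (\ref{ineq}) takes the place of a bound on the weights.

\section{Leaves in the divided power neighbourhood of the diagonal.}

References: \cite{BO}, \cite{Ka}.

\subsubsection*{\v Cech--Alexander complexes.}
Cover the $p$-adic completion of $X$ by finitely many affine opens $X_a$. We require that each $X_a$ has \'etale coordinates adapted to $D$, and that the $\Omega_\tau$ are free on it. Raising the coordinates to the $p$-th power defines a logarithmic Frobenius lift on $X_a$.

Given a tuple $(a_0,\dots,a_r)$, let $\Lambda$ be the ring of functions on $X_{a_0}\cap\dots\cap X_{a_r}$. Let $Q$ be the completion of the logarithmic (exactified) product of the $X_{a_s}$ along this diagonal. Through the $0$-th projection we have $Q=\Lambda[[y]]$, where $y$ is a family of $r\cdot{\rm rank}(\Omega)$ variables.

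Let $P$ be the $p$-completed divided power envelope of the ideal $(y)$. Let $\hP=\prod_\mu\Lambda\,y^{[\mu]}$ be its completion for the divided power filtration $J^{[\bullet]}$. The $n$-th graded piece is the divided power $\gr_J^n=\Gamma^n(\Omega^{\oplus r})$.

These objects are functorial in the tuple. Taking the product over all tuples of a given length gives cosimplicial modules, and we write $\Tot$ for the associated complexes. We call a construction \emph{canonical} if the cosimplicial maps respect it.

By the filtered Poincar\'e lemma, $\Tot P\simeq\Tot\hP\simeq R\Gamma_{\dR}(X)$ and $\Tot J^{[j]}\simeq R\Gamma(X,\Omega^{\ge j})$. On graded pieces this rests on the following formula (\cite{Il}, I.4.3.2), valid for any vector bundle $\mathcal E$:
\begin{equation}\label{decalage}
\big(r\mapsto\Gamma^n(\mathcal E^{\oplus r})\big)\;\simeq\;\wedge^n\mathcal E\,[-n].
\end{equation}

\subsubsection*{The ideals of the leaves.}
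From now on we assume {\bf (S)}.

\begin{lemma}\label{leaves}
There are canonical closed ideals $J_\tau^{[n]}\subset\hP$, for $n\ge0$, with the following property. For each tuple there are families $x_\tau\subset J^{[1]}$ lifting bases of the $\Omega_\tau^{\oplus r}$ such that, writing $x^{[\mu]}=\prod_\tau x_\tau^{[\mu_\tau]}$,
$$\hP=\prod_\mu\Lambda\,x^{[\mu]},\qquad J_\tau^{[n]}=\prod_{|\mu_\tau|\ge n}\Lambda\,x^{[\mu]} .$$
\end{lemma}

\pf First take $r=1$. Then $\hP=\Hom_\Lambda(\cD,\Lambda)$, where $\cD$ is the ring of logarithmic crystalline differential operators, that is, the enveloping algebra of the Lie algebroid $T$. The product of $\hP$ is dual to the coproduct of $\cD$ for which $T$ is primitive. The groupoid law $\hP\to\hP\widehat\otimes_\Lambda\hP$ is dual to the product of $\cD$.

By {\bf (S)}, $T^\tau$ is a Lie subalgebroid and a direct summand of $T$. Let $\cD^\tau$ be its enveloping algebra. By the Poincar\'e--Birkhoff--Witt theorem, $\cD$ has a basis of ordered monomials, part of which is a basis of $\cD^\tau$. The restriction map
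$${\rm res}_\tau:\hP\to\Hom_\Lambda(\cD^\tau,\Lambda)$$
is a surjective ring map. It is compatible with both $\Lambda$-structures, with the augmentation and with the groupoid law.

Take the monomial basis adapted to $T=\bigoplus\Omega_\tau^\vee$. The dual basis then contains a family $x_\tau\subset J^{[1]}\cap\ker({\rm res}_\tau)$ lifting a basis of $\Omega_\tau$. The $x^{[\mu]}$ form a topological basis of $\hP$, as one sees on graded pieces. Those with $\mu_\tau\neq0$ are killed by ${\rm res}_\tau$, since the target has no $p$-torsion. Those with $\mu_\tau=0$ map to a topological basis of the target, again by passing to graded pieces. So the $x^{[\mu]}$ with $\mu_\tau\ne0$ topologically span the kernel.

For general $r$, the ring $\hP$ is the completed tensor product over $\Lambda$ of $r$ copies of the ring just considered. The cosimplicial maps are built from localizations, the $\Lambda$-structures, the augmentation and the groupoid law. Hence the kernel of ${\rm res}_\tau^{\otimes r}$ is canonical. Let $J_\tau^{[n]}$ be the closure of its $n$-th divided power, and let $x_\tau$ be the union of the $r$ copies of the family above. \epf

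\subsubsection*{A smaller model of the Hodge filtration.}

\begin{defin}
The \emph{weight} of a multi-index $\mu=(\mu_\tau)$ is $\wt(\mu)=\sum_\tau\min(|\mu_\tau|,c)$. For $j\in\Z$ we put
$$F^j=\prod_{\wt(\mu)\ge j}\Lambda\,x^{[\mu]}\ \subset\ J^{[j]}.$$
\end{defin}

The ideal $F^j$ is canonical. Indeed, it is the closure of the sum of the products $\prod_\tau J_\tau^{[j_\tau]}$ with $0\le j_\tau\le c$ and $\sum j_\tau\ge j$.

\begin{lemma}\label{poincare}
The map $\Tot F^j\to\Tot J^{[j]}$ is a quasi-isomorphism for every $j$.
\end{lemma}

\pf Both sides are complete for the filtration induced by $J^{[\bullet]}$, so we may pass to graded pieces. The cosimplicial sheaf $\gr_J^n$ is the direct sum of the sheaves $\bigotimes_\tau\Gamma^{\nu_\tau}(\Omega_\tau^{\oplus r})$ with $\sum\nu_\tau=n$. A summand which occurs in $J^{[j]}$ but not in $F^j$ has $\nu_\tau>c$ for some $\tau$. By (\ref{decalage}) and the Eilenberg--Zilber theorem, its cohomology is $\bigotimes_\tau\wedge^{\nu_\tau}\Omega_\tau$. This vanishes, since $\Omega_\tau$ has rank at most $c$. \epf

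\section{Prismatic envelopes and proof of the theorem.}

References: \cite{BS}, \cite{Ko}, \cite{AKN}.

\subsubsection*{Two envelopes.}
The chosen Frobenius lifts make $Q[[u]]$ a $\delta$-algebra over $\fS$ (see \cite{Ko}, \S2, for the exactification). Form the $(p,u)$-completed prismatic envelopes
$$B=Q[[u]]\{y/E\}^\wedge,\qquad A=Q[[u]]\{\varphi(y)/\varphi(E)\}^\wedge .$$
They are canonical, and flat over $\fS$ (\cite{BS}, Prop.\ 3.13). Since $\varphi(y)/\varphi(E)=\varphi(y/E)$, there is a canonical map of $\delta$-$Q[[u]]$-algebras $\Phi:A\to B$. For the same reason, the Frobenius of $Q[[u]]$ extends to a map $\varphi:B\to A$. We recall three standard properties.

\smallskip
\noindent(a) {\it There is a canonical isomorphism $A/E^p=P\otimes_W\fS/E^p$ of $Q[[u]]$-algebras.}

Let $S$ be the $p$-completed divided power envelope of $(E)\subset\fS$. In $S$ the element $\varphi(E)$ is $p$ times a unit. Hence $A\widehat\otimes_\fS S=P\widehat\otimes_W S$ by \cite{BS}, Cor.\ 2.39. Finally, $\fS/E^p$ is a quotient of $S$.

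\smallskip
\noindent(b) {\it The monomials in the $\delta^l(y_i/E)$, $l\ge0$, with all exponents less than $p$, form a basis of the $(p,u)$-complete $\Lambda[[u]]$-module $B$} (compare \cite{AKN}, \S3).

By flatness this can be checked modulo $(p,u)$. Put $b=y_i/E$. The defining relations are $\delta^l(Eb)=\delta^l(y_i)$. Modulo $(p,u)$, the relation of index $0$ kills $y_i$. The relation of index $l+1$ expresses $\delta^l(b)^p$ as a polynomial over $\Lambda/p$ in $b,\dots,\delta^{l-1}(b)$.

\smallskip
\noindent(c) {\it One has $\Tot B\simeq\fM$, and $\varphi:B\to A$ induces $\varphi^*\fM\simeq\Tot A$. The map $\Phi$ then induces the Frobenius of $\fM$.}

The first assertion is the \v Cech--Alexander description of prismatic cohomology. The second can be checked modulo $u$. There $A/u=P$, and the map is the crystalline comparison isomorphism (\cite{BS}, Thm.\ 5.2; \cite{Ko}, Thm.\ 6.3), which modulo $p$ induces the inverse Cartier operator on cohomology sheaves.

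\subsubsection*{The Nygaard completion.}
The next lemma is a form of the known construction of generators for the Nygaard filtration; see \cite{AKN}, \S3.4.

\begin{lemma}\label{gen}
There are elements $e_\mu\in A$ such that $e_\mu\equiv y^{[\mu]}\bmod E^p$ and $\Phi(e_\mu)=E^{|\mu|}b_\mu$, where the $b_\mu$ form a basis of the $(p,u)$-complete $\Lambda[[u]]$-module $B$.
\end{lemma}

\pf Fix one variable $y_i$. Put $b_0=y_i/E\in B$ and $b_{l+1}=-\delta(b_l)$, so that $b_l=\pm\delta^l(b_0)$. Put $h_l=\varphi(b_l)\in A$. We construct $g_l\in A$ with
$$\varphi(g_l)=\varphi(E)^{p^l}h_l,\qquad \Phi(g_l)=E^{p^l}b_l ,$$
starting from $g_0=y_i$. The first identity gives $g_l^p\equiv E^{p^{l+1}}h_l\bmod p$, so we may set
$$g_{l+1}=\big(g_l^p-E^{p^{l+1}}h_l\big)/p .$$
Both identities for $l+1$ follow from $x^p-\varphi(x)=-p\,\delta(x)$. Modulo $E^p$ we have $g_{l+1}=g_l^p/p$. By (a), $g_l$ therefore reduces to $y_i^{[p^l]}$ times a unit of $\Z_p$.

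Take for $e_\mu$ the monomial in the $g_l$ (for all the variables) whose exponents are the base $p$ digits of $\mu$, multiplied by a suitable unit of $\Z_p$. The lemma follows from (b). \epf

By (a) and flatness, the $e_\mu$ form a basis of the $(p,u)$-complete $\Lambda[[u]]$-module $A$. The ideals $N^j=\Phi^{-1}(E^jB)$ form a canonical multiplicative filtration. By the lemma, $N^j$ is topologically spanned by the $E^{\max(0,j-|\mu|)}e_\mu$. Let
$$\hA=\varprojlim A/N^j=\prod_\mu\Lambda[[u]]\,e_\mu ,$$
with its filtration, again written $N^\bullet$, and the corresponding topology. The map $\Phi$ extends to $\hA$. There are canonical identifications
\begin{equation}\label{Ahat}
\hA/E^p=\hP\otimes_W\fS/E^p,\qquad N^j/(N^{j+1}+EN^{j-1})=\gr^j_J .
\end{equation}
The map $\Tot A\to\Tot\hA$ is a quasi-isomorphism. Indeed, both complexes are $E$-adically complete and without $E$-torsion, and modulo $E$ the map is $\Tot P\to\Tot\hP$.

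\subsubsection*{Lifting the filtration.}
Let $I_\tau^n\subset\hA$ be the inverse image of $J_\tau^{[n]}\otimes\fS/E^p$.

\begin{defin}
For $j\in\Z$, let $G^j\subset\hA$ be the closure of the sum of the ideals
$$E^{pa}\prod_\tau I_\tau^{j_\tau},\qquad a\ge0,\quad 0\le j_\tau\le c,\quad ca+\sum_\tau j_\tau\ge j .$$
\end{defin}

This filtration is canonical, and $E^pG^j\subset G^{j+c}$. We now compute it in a basis.

Choose lifts $f_{\tau,\nu}\in N^{|\nu|}$ of the elements $x_\tau^{[\nu]}\otimes1$, with $f_{\tau,0}=1$. To do so, expand $x_\tau^{[\nu]}$ in the $y^{[\mu]}$ and replace each $y^{[\mu]}$ by $e_\mu$. Put $f_\mu=\prod_\tau f_{\tau,\mu_\tau}\in N^{|\mu|}$. The classes of the $f_\mu$ form a basis of $\gr_J$. By (\ref{Ahat}) it follows that
$$N^j=\prod_\mu E^{\max(0,j-|\mu|)}\Lambda[[u]]\,f_\mu\qquad(j\ge0).$$

\begin{prop}\label{key}
One has $G^j=\prod_\mu E^{p\rho(j-\wt(\mu))}\Lambda[[u]]\,f_\mu$.
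\end{prop}

\pf Call the right-hand side $L^j$. It is closed and contained in $G^j$, and $E^pL^j\subset L^{j+c}$.

We first show that $L^j$ is an ideal. It suffices to prove, by induction on $a\geq 0$, that
$$\hA\cdot L^j\subset L^j+E^{pa}\hA\quad\text{for all } j.$$
This is trivial for $a=0$. Assume it for $a$. The right-hand sides are closed $\Lambda[[u]]$-submodules, so for $a+1$ we need only treat a product $f_{\mu'}f_\mu$, with $j=\wt(\mu)$. By (\ref{Ahat}),
$$f_{\mu'}f_\mu=\prod_\tau\big(\lambda_\tau f_{\tau,\mu_\tau+\mu'_\tau}+E^p\xi_\tau\big),\qquad \lambda_\tau\in\Z,\quad \xi_\tau\in\hA .$$
Expand the product, and for each term let $\Sigma$ be the set of $\tau$ at which the second summand is chosen. The term with $\Sigma=\emptyset$ lies in $L^j$. Each $\tau$ contributes at most $c$ to a weight, so a term with $\Sigma\neq\emptyset$ lies in $E^{p|\Sigma|}\hA\cdot L^{j-c|\Sigma|}$. By the induction hypothesis this is contained in $L^j+E^{p(a+1)}\hA$, as required.

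Now any element of $I_\tau^{j_\tau}$ is a convergent $\Lambda[[u]]$-linear combination of the $f_{\tau,\nu}$ with $|\nu|\ge j_\tau$, plus an element of $E^p\hA$. If all $j_\tau\le c$, expanding a product in the same way gives
$$\prod_\tau I_\tau^{j_\tau}\subset\sum_\Sigma E^{p|\Sigma|}\hA\cdot L^{\sum j_\tau-c|\Sigma|}\subset L^{\sum j_\tau}.$$
Hence $G^j\subset L^j$. \epf

The proposition has two immediate consequences:
\begin{equation}\label{cons}
G^j\subset N^j,\qquad G^j/E^pG^{j-c}=F^j\otimes_W\fS/E^p .
\end{equation}

\subsubsection*{Proof of Theorem \ref{main}.}
Consider the complex of graded $R$-modules $\cC=\bigoplus_j\cC_j\,t^{-j}$, where $\cC_j=\Tot G^j$. We check the hypotheses of Proposition \ref{rigid}.

\smallskip
\noindent{\it Step 1: a bounded minimal model.}
By (\ref{cons}) and Lemma \ref{poincare},
\begin{equation}\label{rees}
\cC/w=\Big(\bigoplus_j\Tot F^j\,t^{-j}\Big)\otimes_W\fS/E^p\simeq\Big(\bigoplus_jR\Gamma(X,\Omega^{\ge j})\,t^{-j}\Big)\otimes_W\fS/E^p .
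\end{equation}
For $j\le0$ we have $\cC_j=\Tot\hA\simeq\varphi^*\fM$. By (\ref{rees}), the cone of $w:\cC_{j-c}\to\cC_j$ is perfect over $\fS$, and it is acyclic for large $j$. So $\cC$ has bounded cohomology, finitely generated over $R$. Let $C\to\cC$ be a minimal graded free resolution.

The sequence $(w,t,p)$ is regular on $R$ and on the terms of $\cC$. We have $R/(w,t,p)=k[u]/u^p$, and by (\ref{rees}) the complex $\cC/(w,t,p)$ is obtained by extension of scalars from $k$. Therefore
\begin{equation}\label{fibre}
C\otimes_Rk\;\simeq\;\cC/\fm\cC=\bigoplus_j\Tot(\gr_F^j/p)\;\simeq\;\bigoplus_jC_j/p ,
\end{equation}
where $\cC/\fm\cC$ is the termwise quotient. The last complex is bounded, so the minimal complex $C$ is bounded.

\smallskip
\noindent{\it Step 2: $\alpha^*C\simeq\varphi^*\fM$.}
The map $\alpha$ is the quotient by the non-zero-divisor $t-1$. Hence $\alpha^*C\simeq\cC/(t-1)=\Tot\hA$.

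\smallskip
\noindent{\it Step 3: $\beta^*C\simeq\fM$.}
Since $G^j\subset N^j$, the rule $xt^{-j}\mapsto E^{-j}\Phi(x)$ defines a $\beta$-linear map $\cC\to\Tot B$. It induces a map of perfect complexes $\beta^*C\to\fM$. It suffices to show that this is a quasi-isomorphism modulo $(p,u)$. By (\ref{fibre}), the reduced map is the total complex of
$$\theta:\bigoplus_j\gr_F^j/p\longrightarrow\overline B=B/(p,u).$$

Let $\overline B_j$ be the image of $E^{-j}\Phi(N^j)$ in $\overline B$. By Lemma \ref{gen} it is spanned by the $b_\mu$ with $|\mu|\le j$. So the $\overline B_j$ form a canonical increasing exhaustive filtration. Moreover $E^{-j}\Phi$ induces, through (\ref{Ahat}), an isomorphism $\gr_J^j/p\cong\overline B_j/\overline B_{j-1}$.

The map $\theta$ sends $\gr^j_F/p$ into $\overline B_j$. On graded pieces it induces the natural map $\gr^j_F/p\to\gr^j_J/p$, whose total complex is a quasi-isomorphism by Lemma \ref{poincare}. Hence $\Tot\theta$ is a quasi-isomorphism.

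\smallskip
\noindent{\it Step 4: conclusion.}
By Steps 2 and 3, $\varphi^*\beta^*C\simeq\alpha^*C$. Proposition \ref{rigid} gives $C\cong\bigoplus_jC'_j\otimes_WR\,\varepsilon_j$.

Base change to $R/(w,E)=W[t]$. By (\ref{rees}), the Rees complex of the Hodge filtration is $\bigoplus_j C'_j\otimes_WW[t]\,\varepsilon_j$. This proves (ii) and shows that $C'_j\simeq C_j$.

Base change along $\alpha$ and $\beta$ gives the two isomorphisms of (i). The Frobenius is the natural map from the degree $0$ part of $C$ to $\beta^*C$, and it sends $t^j\varepsilon_j$ to $E^j\varepsilon_j$. This completes (i). Finally, (iii) follows from (i), (ii) and (\ref{etale}). \epf

\subsubsection*{Compatibility with operators.}
The isomorphisms in (iii) depend on choices, but they have the following functorial consequence.

\begin{cor}\label{operators}
Assume {\bf (S)}. Let a $W$-algebra $\mathbb T$ act on $L=\rH^i(\varphi^*\fM/p^m)$ and on the three modules of Theorem \ref{main}{\rm(iii)}, compatibly with the comparison maps and the Hodge filtration. Let $\epsilon\in\mathbb T$ act as an idempotent on \'etale cohomology. Then $\epsilon$ acts as an idempotent on all three modules, and its three images are isomorphic.

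If $m=1$, each element of $\mathbb T$ commuting with $\epsilon$ has the same characteristic polynomial on the three images.
\end{cor}

\pf By Theorem \ref{main}(i), $L$ is a direct sum of modules $\fS/p^a$ with $a\le m$, and $L/E$ is the de Rham cohomology. In particular $L$ embeds in the module (\ref{etale}), so $\epsilon$ is idempotent on $L$. By Krull--Schmidt, $\epsilon L$ is again a sum of modules $\fS/p^a$. It determines both the \'etale and the de Rham image, and these are isomorphic.

By Theorem \ref{main}(ii), the Hodge filtration on $L/E$ consists of direct summands, and its graded module is the Hodge cohomology. These properties pass to the image of $\epsilon$.

If $m=1$, then $\epsilon L$ is free over $k[[u]]$. By (\ref{etale}), the characteristic polynomial of an operator on $\epsilon L$ is the \'etale one, so its coefficients lie in $k$. It is therefore unchanged by reduction modulo $u$. \epf

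\section{Application to Hilbert modular varieties.}

References: \cite{DT}, \cite{FC}, \cite{La}.

\subsubsection*{Notation.}
Let $F$ be a totally real field of degree $d$ with ring of integers $\fo$. Let $M$ be the fine moduli scheme of $\mathfrak c$-polarized Hilbert--Blumenthal abelian schemes with $\mu_{\mathfrak n}$-level structure, denoted $M^1$ in \cite{DT}, under their hypothesis (NT). A finite disjoint union of such schemes, for several $\mathfrak c$, is also allowed.

Assume that the odd prime $p$ is unramified in $F$ and prime to $\mathfrak c$ and $\mathfrak n$. Take $k$ finite and containing the residue fields of $F$ above $p$. We regard $M$ as a $W$-scheme and fix an embedding $\overline K\to\C$. Then the set $J_F$ of embeddings of $F$ is $\Hom(\fo,W)$.

Let $f:\cA\to M$ be the universal abelian scheme and $\Mb$ a smooth projective toroidal compactification. The action of $\fo$ decomposes $R^1f_*W$ into local systems $\mathbb H_\tau$ of rank two on $M^{\rm an}$. It also decomposes the canonical extension $\cH$ of $\cH^1_{\dR}(\cA/M)$ into bundles $\cH_\tau$, with Hodge lines $\om^\tau$. The polarization trivializes $\wedge^2\mathbb H_\tau$ and $\wedge^2\cH_\tau$, and we omit twists by these. For $n\in\mathbb N[J_F]$ and $J\subset J_F$ put
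$$\V_n=\bigotimes_\tau\Sym^{n_\tau}\mathbb H_\tau,\qquad \cV_n=\bigotimes_\tau\Sym^{n_\tau}\cH_\tau,\qquad \kappa(J)=\sum_{\tau\in J}(n_\tau+2)\tau-\sum_{\tau\notin J}n_\tau\tau .$$

A \emph{Hecke correspondence} is a pair of finite \'etale covers $M\leftarrow M'\to M$ of level prime to $p$, with an $\fo$-linear prime-to-$p$ isogeny between the two pull-backs of $\cA$. A \emph{Hecke operator} is a $W$-linear combination of the resulting operators. On the cohomology of $\om^{\kappa(J)}$ we use the normalization induced by the BGG complex.

\subsubsection*{Statement of the theorem.}

\begin{theo}\label{hilbert}
Suppose that $n_\tau\le p-3$ for every $\tau\in J_F$.

\noindent{\rm (i)} For all $i$ and all $1\le m\le\infty$ there are isomorphisms of $W$-modules
$$\rH^i(M^{\rm an},\V_n/p^m)\;\cong\;\rH^i_{\dR}(\Mb,\cV_n/p^m)\;\cong\;\bigoplus_{J\subset J_F}\rH^{i-|J|}(\Mb,\om^{\kappa(J)}/p^m).$$
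In particular the BGG spectral sequence degenerates modulo every power of $p$.

\noindent{\rm (ii)} For $m=1$, every Hecke operator has the same characteristic polynomial on the three spaces.
\end{theo}

\subsubsection*{The cotangent bundle of the Kuga--Sato variety.}
Let $s=\max_\tau n_\tau$, and let $\cA^s$ be the $s$-fold fibre power of $\cA$ over $M$. We use the following facts (\cite{DT}, \S6; \cite{FC}, VI.1; \cite{La}, Thm.\ 2.15).

For suitable fans, $\cA^s$ has a smooth projective compactification $X$ over $W$ whose boundary has simple normal crossings. It has a log smooth map to $\Mb$. The relative logarithmic de Rham cohomology is $\wedge^\bullet(\cH^{\oplus s})$, and the relative Hodge cohomology is the associated graded bundle. Prime-to-$p$ isogenies and changes of level extend to the compactifications after refining the fans. Such refinements do not change Hodge cohomology, so they do not change de Rham or prismatic cohomology either. If $s=0$ we take $X=\Mb$.

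\begin{lemma}\label{kuga}
The logarithmic cotangent bundle of $X$ is a direct sum of integrable subbundles $\Omega_\tau$, $\tau\in J_F$, of rank $s+1$.
\end{lemma}

\pf Over $\C$, the universal cover of $\cA^s$ has coordinates $(z_\tau,v_{1,\tau},\dots,v_{s,\tau})_{\tau\in J_F}$, and the covering group acts on each block separately. Let $\Omega_{\tau,\C}$ be spanned by ${\rm d}z_\tau$ and the ${\rm d}v_{l,\tau}$. It is integrable. We must show that the corresponding projectors are defined over $W$ and extend to $X$.

Let $\pi:\cA^\natural\to\cA^s$ be the universal vector extension. Its canonical connection \cite{MM} identifies the tangent bundle of $\cA^\natural$ over $W$ with the pull-back of $T_M\oplus{\rm Lie}(\cA^\natural)$. Both summands are modules over $\fo\otimes W=W^{J_F}$, the first by the Kodaira--Spencer isomorphism. This gives projectors on the tangent bundle of $\cA^\natural$, defined over $W$.

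Over $\C$, in horizontal coordinates $a_{l,\tau},b_{l,\tau}$, the map $\pi$ is given by $v_{l,\tau}=a_{l,\tau}z_\tau+b_{l,\tau}$. So it is a product over $\tau$. Hence the projectors preserve $\ker({\rm d}\pi)$ and descend to the required ones on $\cA^s_\C$. Both statements are identities between maps of vector bundles on flat $W$-schemes, so they hold over $W$. By faithfully flat descent we obtain the projectors on $\cA^s$.

Near the boundary, $X_\C$ is locally a torus embedding whose characters are exponentials of linear forms in the coordinates $z$ and $v$ attached to a cusp. So the ${\rm d}z_\tau$ and ${\rm d}v_{l,\tau}$ form a basis of the logarithmic cotangent bundle there. The generic points of the boundary have characteristic zero, so the projectors are regular at these points. They extend to all of $X$ by normality. Integrability can be checked over $\C$. \epf

\subsubsection*{Proof of Theorem \ref{hilbert}.}
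Since $s+1\le p-2$, Lemma \ref{kuga} shows that $X$ satisfies {\bf (S)}. It remains to cut $\V_n$ out of the cohomology of $X$. By the Hodge cohomology of a filtered bundle with connection on $\Mb$ we mean the hypercohomology of its graded de Rham complex.

\smallskip
\noindent{\it Step 1: tensor powers.}
In Betti, de Rham and Hodge cohomology modulo $p^m$ there is a Leray spectral sequence converging to the cohomology of $X$ (of $\cA^s$ in the Betti case). Its second page is the cohomology of the base with coefficients in $\wedge^\bullet(\mathbb H^{\oplus s})$ or $\wedge^\bullet(\cH^{\oplus s})$, where $\mathbb H=\bigoplus_\tau\mathbb H_\tau$. In the last two theories, one takes an affine cover of $\Mb$ and filters by the sum of the \v Cech degree and the degree of forms coming from the base.

Let $\Pi$ be the monoid of tuples $(a_1,\dots,a_s)\in\fo^s$ with all $a_l$ prime to $p$. It acts on $\cA^s$ by isogenies, hence on the three spectral sequences. The coefficients are direct sums of the pieces
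$$\bigotimes_{l,\tau}\wedge^{e_{l,\tau}}\cH_\tau,\qquad e_{l,\tau}\in\{0,1,2\},$$
and of their Betti analogues. On such a piece $\Pi$ acts by the character $\chi_e(a)=\prod\tau(a_l)^{e_{l,\tau}}$.

These characters are distinct modulo $p$. Indeed, if $s\ge1$ then $p\ge5$. For each $l$ and each prime of $F$ above $p$, the $e_{l,\tau}$ are base $p$ digits of the exponent of $\chi_e$ on the residue field, and they are all less than $p-1$.

Take $e_{l,\tau}=1$ for $l\le n_\tau$, and $e_{l,\tau}=0$ otherwise. Localize at the maximal ideal of $W[\Pi]$ defined by $\chi_e$. Each spectral sequence then has a single row. So the localized cohomology of $X$ in degree $i+\sum n_\tau$ is the cohomology of the base in degree $i$, with coefficients in $\bigotimes_\tau\mathbb H_\tau^{\otimes n_\tau}$ or $\bigotimes_\tau\cH_\tau^{\otimes n_\tau}$. By Corollary \ref{operators}, these groups are isomorphic in the three theories.

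\smallskip
\noindent{\it Step 2: symmetric powers.}
Since $n_\tau<p$, the idempotents of the symmetric groups decompose $\bigotimes_\tau\mathbb H_\tau^{\otimes n_\tau}$ into one copy of $\V_n$ and copies of the $\V_{n-2b}$ with $0\neq b\in\mathbb N[J_F]$. They decompose the de Rham coefficients in the same way. By induction on $\sum n_\tau$ and cancellation of finitely generated $W$-modules, the three cohomology groups with coefficients of weight $n$ are isomorphic.

The graded de Rham complex of $\cV_n$ is the tensor product over $\tau$ of the complexes
$$\gr\Sym^{n_\tau}\cH_\tau\longrightarrow\gr\Sym^{n_\tau}\cH_\tau\otimes\om^{2\tau}.$$
On the line of Hodge degree $q$, the differential is $q$ times the Kodaira--Spencer isomorphism. It is invertible for $1\le q\le n_\tau$. So this complex is the direct sum of $\om^{-n_\tau\tau}$, of $\om^{(n_\tau+2)\tau}[-1]$ and of an acyclic complex. Taking the tensor product gives $\bigoplus_J\om^{\kappa(J)}[-|J|]$. This proves the isomorphisms of (i). Degeneration follows by counting lengths.

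\smallskip
\noindent{\it Step 3: Hecke operators.}
Pull-backs and isogenies act in all the theories by functoriality. For traces, take a Galois cover of $M$ of level prime to $p$, with group $\Delta$, which dominates $M'$. Let $X''$ be a $\Delta$-equivariant compactification of the corresponding Kuga--Sato variety, mapping to $X$.

The normalization of $X$ in this cover is tamely ramified. Hence $R\Gamma(X)\simeq R\Gamma(\Delta,R\Gamma(X''))$ in Hodge cohomology. The same then holds in de Rham cohomology, and in prismatic cohomology by reduction modulo $E$. It also holds in \'etale cohomology, and for the intermediate cover $M'$. The trace is corestriction in group cohomology, so it commutes with the comparison maps.

Hecke operators commute with $\Pi$. Corollary \ref{operators} therefore gives (ii) for the tensor powers of Step 1. On a summand $\V_{n-2b}$ the action is twisted by the action of the isogeny on $\bigotimes_\tau(\wedge^2\mathbb H_\tau)^{b_\tau}$. If the isogeny multiplies the polarization by $\nu\in F^\times$, this twist is the scalar $\prod\tau(\nu)^{b_\tau}$ in all three theories. So the twisted operator is again a Hecke operator, and the induction of Step 2 proves (ii). \epf

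\subsubsection*{Modular forms modulo $p$.}
Let $\mathbb T$ be a commutative $W$-algebra of Hecke operators and $\fm$ a maximal ideal containing $p$. By a modular form of weight $\kappa$ we mean a section of $\om^\kappa$ on $\Mb$.

\begin{cor}\label{lifting}
Let $\kappa=\sum k_\tau\tau$ with $2\le k_\tau\le p-1$ for all $\tau$, and put $n_\tau=k_\tau-2$.

\noindent{\rm (i)} One has $\dim_k\rH^0(\Mb,\om^\kappa/p)_\fm\le\dim_k\rH^d(M^{\rm an},\V_n/p)_\fm$. So the eigenvalues of any mod $p$ eigenform of weight $\kappa$ occur in the middle Betti cohomology of the same weight and level.

\noindent{\rm (ii)} The following conditions are equivalent:
\begin{itemize}
\item[{\rm(a)}] $\rH^i(M^{\rm an},\V_n/p)_\fm=0$ for all $i\neq d$;
\item[{\rm(b)}] for every $J\subset J_F$, the module $\rH^i(\Mb,\om^{\kappa(J)})_\fm$ is zero for $i\neq d-|J|$ and free over $W$ for $i=d-|J|$.
\end{itemize}
When they hold, every form in $\rH^0(\Mb,\om^\kappa/p^m)_\fm$ lifts to a form over $W$ of the same weight and level.
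\end{cor}

\pf By Theorem \ref{hilbert}(ii) and the Brauer--Nesbitt theorem,
$$\dim_k\rH^i(M^{\rm an},\V_n/p)_\fm=\sum_J\dim_k\rH^{i-|J|}(\Mb,\om^{\kappa(J)}/p)_\fm .$$
Since $\kappa(J_F)=\kappa$, this gives (i). A perfect complex over $W$ is a free module placed in one degree if and only if its reduction modulo $p$ is concentrated in that degree. This gives the equivalence in (ii). The last assertion is the case $J=J_F$ of (b). \epf

\begin{rem}
1) Caraiani and Tamiozzo \cite{CT} prove that the mod $p$ Betti cohomology of Hilbert modular varieties is concentrated in the middle degree at maximal ideals whose Galois representation has non-solvable image. Corollary \ref{lifting} transfers results of this kind to coherent cohomology, with no relation between $p$ and $d$.

2) Theorem \ref{main} applies to other Shimura varieties whose domain is a product. For the Hilbert--Siegel variety of genus $g$, at a prime of good reduction, the Kodaira--Spencer isomorphism splits the logarithmic cotangent bundle into $d$ integrable summands of rank $g(g+1)/2$. So the theorem holds for its smooth projective toroidal compactifications as soon as $g(g+1)/2\le p-2$, for every $F$.
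\end{rem}

\end{document}
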